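\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}} \newcommand{\RR}{\mathbb{R}} \newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ggo}{\mathfrak{g}} \newcommand{\hg}{\mathfrak{h}} \newcommand{\kg}{\mathfrak{k}}
\newcommand{\qg}{\mathfrak{q}} \newcommand{\pg}{\mathfrak{p}} \newcommand{\sg}{\mathfrak{s}}
\newcommand{\ug}{\mathfrak{u}} \newcommand{\vg}{\mathfrak{v}} \newcommand{\wg}{\mathfrak{w}}
\newcommand{\mg}{\mathfrak{m}} \newcommand{\lgo}{\mathfrak{l}} \newcommand{\ngo}{\mathfrak{n}}
\newcommand{\sog}{\mathfrak{so}}
\newcommand{\bG}{\mathbf{G}} \newcommand{\bK}{\mathbf{K}} \newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}} \newcommand{\bS}{\mathbf{S}}
\newcommand{\ddb}{i\partial\bar\partial} \newcommand{\Sph}{S^7_{\CC}}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker} \DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
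\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Chern-Ricci flow and uniformization]{On the Chern-Ricci flow and the uniformization of locally homogeneous hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the universal cover of every compact locally homogeneous hermitian manifold on which the Chern-Ricci flow is immortal, that is, whose canonical bundle is nef. It is the product of a homogeneous bounded domain, a complex vector space, a complex semisimple Lie group and some copies of the $7$-dimensional complex sphere. No assumption is made on the transitive group. In particular, we obtain the exact list of universal covers of locally homogeneous, possibly non-K\"ahler, Calabi-Yau manifolds. We also prove that ancient solutions give rise to bundles over flag manifolds, and that the canonical bundle is semiample whenever the Kodaira dimension is nonnegative.
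\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A family $\omega(t)$ of hermitian metrics on a complex manifold $(M,J)$ solves the {\it Chern-Ricci flow} (CRF) when
\begin{equation}\label{CRF}
\frac{\partial}{\partial t}\omega=-2p(\omega), \qquad\mbox{where}\qquad p(\omega)=-\ddb\log\det(g_{j\bar k})
\end{equation}
is the Chern-Ricci form (see \cite{Gll,TW1,TW3}). A solution is {\it immortal} if it exists for all $t\geq 0$, {\it ancient} if it exists for all $t\leq 0$, and {\it eternal} if it is both. On a compact manifold, immortality does not depend on the initial metric and means that the canonical bundle $K_M$ is nef (see \cite{TW1,TWY}). A main goal of the subject is to learn what the behavior of the flow says about the complex manifold. We study this for compact connected manifolds which are {\it locally homogeneous}, in the sense that some hermitian metric on $M$ lifts to a metric on the universal cover $X$ with a transitive group of holomorphic isometries. The class contains every compact quotient $\Gamma\backslash G$ of a Lie group with a left-invariant complex structure.

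Lauret and Rodr\'\i guez Valencia \cite{LR} observed that an invariant solution is the straight line $\omega_0-2tp$, so that it is immortal precisely when $p\leq 0$, and they described its limit solitons (see \cite{L} for homogeneous spaces). This leaves open which complex manifolds satisfy the inequality. The answer is classical for invariant K\"ahler metrics (see \cite{Hn}). For surfaces it follows from the classification, and the flow has been studied in detail in \cite{TW2,TWY,FTWZ,AT}. In higher dimension, compact Chern flat manifolds are covered by complex Lie groups \cite{Bth}, and the unimodular Lie algebras of real dimension six with a nonzero closed $(3,0)$-form are listed in \cite{OU}. Nilpotent Lie groups, which have $p=0$ (see \cite[Proposition 2.1]{LR}), were recently shown to be covered by $\CC^n$ in \cite{HRSTW}, as conjectured by Hasegawa \cite{Hsg}. On the other hand, Kanda \cite{Knd} found a solvmanifold whose universal cover is not even Stein.

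Our aim is to treat all dimensions and all groups. Let
$$
\Sph=\{z\in\CC^8: z_1^2+\dots+z_8^2=1\},
$$
and let $L$ stand for a simply connected complex semisimple Lie group. Any factor in the products below may be a point. We prove in Sections \ref{flat-sec}, \ref{imm-sec} and \ref{kod-sec} the following, for every compact locally homogeneous $M$ with universal cover $X$:

\begin{itemize}
\item If $M$ admits an immortal CRF-solution, or equivalently if $K_M$ is pseudoeffective, then there are a homogeneous bounded domain $D$ and a biholomorphism
$$
X\simeq D\times\CC^k\times L\times(\Sph)^m.
$$

\item If $M$ admits an eternal solution, or equivalently if its first Bott-Chern class vanishes, then $X\simeq\CC^k\times L\times(\Sph)^m$. All of these products occur.

\item If $M$ admits an ancient solution, or equivalently if $K_M^{-1}$ is pseudoeffective, then $X$ is a holomorphic fiber bundle over a flag manifold, with fiber covered by $\CC^k\times L\times(\Sph)^m$.

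\item If the Kodaira dimension of $M$ is nonnegative, then it equals $\dim D$, the bundle $K_M$ is semiample and $D$ is symmetric. All the products with $D$ symmetric occur.
\end{itemize}

The solutions in these statements need not be locally homogeneous. Thus, if $X$ is not Stein or if $\pi_2(M)\ne 0$, then every hermitian metric on $M$ develops a singularity in finite time. The first two items may be viewed as hermitian counterparts of the Alekseevskii conjecture, proved in \cite{BL}, and of the flatness of homogeneous Ricci flat manifolds \cite{AK}. The compact quotients of $\Sph$ were found by Kobayashi and Yoshino \cite{KY}; our result says that this is the only exceptional factor.

The starting point, in Section \ref{chern}, is that unimodularity turns the norm of the canonical bundle into a polynomial, and the complexified action exists as long as this polynomial does not vanish. The construction uses the anticanonical map of Tits \cite{Tts}, and is modeled on the determinant criterion for the completeness of left-invariant affine structures (see \cite{GH}). We apply it in Section \ref{null-sec} to the fibration of Hano and Kobayashi \cite{HK}, whose fibers $F$ are the leaves of $\Ker p$, and we find that a complex Lie group is transitive on $F\times\overline{F}$. In Section \ref{flat-sec}, this double transitivity reduces the classification of the fibers to Onishchik's factorizations of simple Lie algebras \cite{On1}. The base is identified in Section \ref{imm-sec} with the help of the theorem of Dorfmeister and Nakajima \cite{DN} on homogeneous K\"ahler manifolds. In Section \ref{conv-sec} we check that $D$ is the factor which survives in the rescaled flow.

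Section \ref{ex-sec} is devoted to examples. They show that non-symmetric domains do appear, that the first item has no converse, and that the classification fails for non-unimodular groups. We do not determine exactly which non-symmetric domains occur.

\section{Chern-Ricci form}\label{chern}

Let $X=G/H$ be a simply connected hermitian manifold of complex dimension $n$, on which a connected unimodular Lie group $G$ acts effectively and transitively by holomorphic isometries, with compact isotropy $H$ at a point $o$. We call such an $X$ {\it unimodular}. The group $H$ is connected, and we put $h=\dim H$. The Chern-Ricci form $p$ is closed, of type $(1,1)$, and the same for all $G$-invariant metrics. If $v$ is a local holomorphic frame of $K_X$, then $p=\ddb\log|v|^2$. We write $p\leq 0$ when $p(w,Jw)\leq 0$ for all $w$.

Let $\bG$ be the simply connected complex Lie group with Lie algebra $\ggo_\CC$, and let $\sigma$ be its conjugation relative to $\ggo$. Each $\zeta=\xi+i\eta\in\ggo_\CC$ defines a real holomorphic vector field $\zeta_X=\xi_X+J\eta_X$, where $\xi_X$ generates $\exp(s\xi)$. These fields may be incomplete, so $\bG$ only acts locally on $X$. The evaluation map $\ggo_\CC\to(T_xX,J)$ is complex linear, and its kernel $\qg_x$ is a subalgebra such that
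$$
\qg_x+\overline{\qg}_x=\ggo_\CC, \qquad \qg_o\cap\overline{\qg}_o=\hg_\CC.
$$
For any complex subspace $\qg$, the conditions $\qg+\overline{\qg}=\ggo_\CC$ and $\qg+\ggo=\ggo_\CC$ are equivalent.

Pulling back by evaluation, we identify the fiber of $K_X$ at $x$ with the line
$$
\ell_x\subset E:=\Lambda^n\ggo_\CC^*
$$
spanned by a decomposable form with kernel $\qg_x$. This makes $K_X$ a holomorphic subbundle of $X\times E$. The map $K_X\to E$ is holomorphic and $G$-equivariant, so it also intertwines the vector fields defined by $\ggo_\CC$.

\begin{lemma}\label{poly}
There is a $\bG$-invariant polynomial $\Delta$ on $E\times E$ such that:
\begin{itemize}
\item[(i)] $\delta(v):=\Delta(v,\overline{v})$ equals $|v|^4$ for all $x\in X$ and $v\in\ell_x$;
\item[(ii)] if $v,w$ are decomposable and $\Delta(v,w)\ne 0$, then $\Ker v+\Ker w=\ggo_\CC$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\dim\ggo=2n+h$ and $\ggo$ is unimodular, there is an equivariant isomorphism $\Lambda^{2n}\ggo_\CC^*\simeq\Lambda^h\ggo_\CC$. Let $\beta$ be the bilinear form induced on $\Lambda^h\ggo_\CC$ by the Killing form (the product of $\CC$ if $h=0$), and set $\Delta(v,w)=c\,\beta(v\wedge w,v\wedge w)$ for a constant $c$. Part (ii) holds because its conclusion is equivalent to $v\wedge w\ne 0$.

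If $0\ne v\in\ell_o$, then $v\wedge\overline{v}$ corresponds to a generator of $\Lambda^h\hg_\CC$. The Killing form is negative definite on $\hg$, as $H$ is compact and the action is effective. We can therefore choose $c$ so that (i) holds at $o$, and then it holds everywhere by invariance.
\end{proof}

It follows that if $\phi$ is a holomorphic map into $X$ and $v$ is a nowhere zero holomorphic map into $E$ with $v\in\ell_\phi$, then
\begin{equation}\label{pot}
\ddb\log\delta(v)=2\phi^*p.
\end{equation}
Consider the $G$-equivariant map
$$
\mu:X\longrightarrow\ggo^*, \qquad \mu(x)(\xi)=\frac{d}{ds}\Big|_{s=0}\log\delta(e^{is\xi}v), \qquad 0\ne v\in\ell_x.
$$
On $K_X$ minus the zero section, the $1$-form $(d\log\delta)\circ J$ is invariant and has differential $-4p$. Cartan's formula gives
\begin{equation}\label{moment}
d\mu(\xi)=4p(\xi_X,\cdot), \qquad\forall\xi\in\ggo.
\end{equation}
In particular, if $x(s)$ is an integral curve of $J\xi_X$ and $0\ne v\in\ell_{x(0)}$, then
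\begin{equation}\label{second}
(\log\rho)''(s)=4p(\xi_X,J\xi_X)|_{x(s)}, \qquad\mbox{where}\qquad \rho(s):=\delta(e^{is\xi}v).
\end{equation}
Note that $\rho$ is defined on all of $\RR$ and is an {\it exponential polynomial}, i.e. a finite sum of terms $cs^je^{\lambda s}$ with $c,\lambda\in\CC$.

\begin{lemma}\label{escape}
Let $\zeta:[0,s_0]\to\ggo_\CC$ be continuous and let $a(s)\in\bG$ solve $a'a^{-1}=\zeta$, $a(0)=e$. If $v\in\ell_x$ and $\delta(a(s)v)\ne 0$ for all $s\in[0,s_0]$, then the integral curve $x(s)$ of the time-dependent field $\zeta(s)_X$ starting at $x$ exists on $[0,s_0]$.
\end{lemma}

\begin{proof}
The kernel of $a(s)v$ is $\qg(s)=\Ad(a(s))\qg_x$, and $\qg(s)+\ggo=\ggo_\CC$ by Lemma \ref{poly}, (ii). So there is a continuous $\eta:[0,s_0]\to\ggo$ with $\zeta(s)-\eta(s)\in\qg(s)$. As long as $x(s)$ exists, we have $\ell_{x(s)}=a(s)\ell_x$, and hence $\qg_{x(s)}=\qg(s)$. Thus $x(s)$ is an integral curve of $\eta(s)_X$. This means that $x(s)=g(s)x$, where $g:[0,s_0]\to G$ solves $g'g^{-1}=\eta$, $g(0)=e$. The curve therefore stays in a compact set, and the lemma follows.
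\end{proof}

\section{Null foliation}\label{null-sec}

Let $X=G/H$ be unimodular. By \eqref{moment}, $\Ker p=\Ker d\mu$. If $K$ is the identity component of the stabilizer of $\mu(o)$, then the leaves of $\Ker p$ are the fibers of the Hano-Kobayashi fibration
$$
\pi:X=G/H\longrightarrow B:=G/K.
$$
The fiber $F=K/H$ is a closed complex submanifold, $B$ is simply connected, and $p=\pi^*p_B$ for an invariant symplectic form $p_B$. Let $\bK$ be the simply connected complex Lie group with Lie algebra $\kg_\CC$; its conjugation is also denoted by $\sigma$. We fix a unit vector $v\in\ell_o$ and define a holomorphic function on $\bG$, and so on $\bK$, by $f(a)=\Delta(av,\overline{v})$. We have $f(e)=1$ and
\begin{equation}\label{polar}
\Delta(av,\overline{bv})=f(\sigma(b)^{-1}a).
\end{equation}
We will use {\it polarization}: a function which is holomorphic in $a$ and antiholomorphic in $b$ is determined by its values at $a=b$.

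The next result needs no assumption on the sign of $p$.

\begin{proposition}\label{double}
The vector fields of $\kg_\CC$ integrate to a holomorphic action of $\bK$ on $F$. Moreover,
\begin{equation}\label{transv}
(\qg_x\cap\kg_\CC)+(\overline{\qg}_y\cap\kg_\CC)=\kg_\CC, \qquad\forall x,y\in F.
\end{equation}
\end{proposition}

\begin{proof}
For $a\in\bK$ near $e$, the point $a\cdot o$ is defined and lies in $F$. Since $p$ vanishes on $F$, the function $\log\delta(av)$ is pluriharmonic by \eqref{pot}. Thus $\delta(av)=|u(a)|^2$ near $e$, with $u$ holomorphic and $u(e)=1$. Polarization gives
$$
f(\sigma(b)^{-1}a)=u(a)\overline{u(b)}.
$$
Setting $a=e$ or $b=e$ identifies the two factors, and we obtain $f(ba)=f(b)f(a)$ near $e$, hence on all of $\bK$. So $f$ has no zeros on $\bK$, and by \eqref{polar},
\begin{equation}\label{nonzero}
\Delta(av,\overline{bv})\ne 0, \qquad\forall a,b\in\bK.
\end{equation}
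As $K$ is connected and transitive on $F$, every line $\ell_x$ with $x\in F$ is spanned by some $av$, $a\in\bK$. By Lemma \ref{escape}, all the fields of $\kg_\CC$ are complete on $F$, and Palais' theorem gives the action.

It also follows from \eqref{nonzero} that $\qg_x+\overline{\qg}_y=\ggo_\CC$ for $x,y\in F$, so $\dim(\qg_x\cap\overline{\qg}_y)=h$. If $r=\dim_\CC F$, then each summand in \eqref{transv} has dimension $r+h$. Their sum thus has dimension at least $2r+h=\dim\kg$, concluding the proof.
\end{proof}

Any two points of $F$ are joined by a chain of entire curves $z\mapsto\exp(z\zeta)x$. Hence bounded plurisubharmonic functions, and bounded holomorphic functions, are constant on $F$. We now combine this with an argument familiar from the theory of Monge-Amp\`ere foliations (cf. \cite{Brn}).

\begin{proposition}\label{lift}
Assume that $\epsilon p\geq 0$, where $\epsilon=\pm1$.
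\begin{itemize}
\item[(i)] $B$ has an invariant complex structure for which $\pi$ is holomorphic and $\epsilon p_B$ is a K\"ahler form.
\item[(ii)] Let $\zeta:[0,s_0]\to\ggo_\CC$ be continuous, and let $y:[0,s_0]\to B$ be an integral curve of $\zeta(s)_B$. Then the integral curve of $\zeta(s)_X$ starting at any point of $\pi^{-1}(y(0))$ exists on $[0,s_0]$.
\item[(iii)] $\pi$ is a holomorphic fiber bundle. It is trivial if $B$ is biholomorphic to a convex domain.
\end{itemize}
\end{proposition}

\begin{proof}
Put $y_0=\pi(o)$. For $x\in F$, the isomorphism $T_xX/T_xF\simeq T_{y_0}B=\ggo/\kg$ defines a complex structure $J_x$ on $\ggo/\kg$, compatible with the fixed symplectic form $\epsilon p_B$. Its $(-i)$-eigenspace is $(\qg_x+\kg_\CC)/\kg_\CC$, which depends holomorphically on $x$. Thus $x\mapsto J_x$ is a holomorphic map from $F$ to the Siegel upper half space. The latter is biholomorphic to a bounded domain, so the map is constant. By homogeneity, $J$ descends to an invariant almost complex structure on $B$, which is integrable because $\pi$ is a submersion preserving $J$. This proves (i).

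Let $\pg\subset\ggo_\CC$ be the subalgebra of fields on $B$ vanishing at $y_0$, and let $\bP\subset\bG$ be the corresponding connected Lie subgroup. For $(a,c)\in\bG\times\bP$ near the identity, we have $\pi(ac\cdot o)=\pi(a\cdot o)$. Since $p=\pi^*p_B$, formula \eqref{pot} shows that
$$
\delta(acv)=\delta(av)\,|u(a,c)|^2,
$$
with $u$ holomorphic and $u(e,e)=1$. As $|u(a,e)|=1$, we get $u(a,e)=1$. By polarization,
$$
f(\sigma(a_1c_1)^{-1}ac)=f(\sigma(a_1)^{-1}a)\,u(a,c)\,\overline{u(a_1,c_1)}.
$$
Taking $a=c_1=e$, we find that $f(bc)=f(b)u(e,c)$ for $b$ near $e$, and so $u(e,c)=f(c)$. By analytic continuation, $f$ is a character of $\bP$ and
\begin{equation}\label{Pnz}
\delta(cv)=|f(c)|^2\ne 0, \qquad\forall c\in\bP.
\end{equation}

In (ii) we may assume that the starting point is $o$. Choose a continuous $\eta:[0,s_0]\to\ggo$ such that $\zeta(s)-\eta(s)$ vanishes at $y(s)$. Solve $a'a^{-1}=\zeta$ and $g'g^{-1}=\eta$ with $a(0)=g(0)=e$, regarding $g(s)$ in $G$ or in $\bG$ as needed. Then $y(s)=g(s)y_0$, and $c=g^{-1}a$ satisfies
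$$
c'c^{-1}=\Ad(g^{-1})(\zeta-\eta)\in\pg.
$$
Hence $c(s)\in\bP$ and $\delta(a(s)v)=\delta(c(s)v)\ne 0$ by \eqref{Pnz}. Part (ii) now follows from Lemma \ref{escape}.

Finally, let $\Omega\subset B$ be an open set identified with a convex domain of $\CC^d$ containing $0$. By Cartan's Theorem B, there are holomorphic maps $\zeta_j:\Omega\to\ggo_\CC$ such that the value of $\zeta_j(y)_B$ at $y$ is the $j$-th coordinate vector. The segment $s\mapsto sy$ is an integral curve of $\sum y_j\zeta_j(sy)$. Lifting it by (ii), we obtain a map $\Omega\times\pi^{-1}(0)\to\pi^{-1}(\Omega)$. It is holomorphic, since the differential equation depends holomorphically on $y$ and on the unknown. It is bijective, since the reversed segments can also be lifted. This proves (iii).
\end{proof}

\section{Chern-Ricci flat manifolds}\label{flat-sec}

In this section we classify the leaves of $\Ker p$, up to covering.

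\begin{theorem}\label{leaves}
If $X$ is unimodular, then the universal cover of any leaf of $\Ker p$ is biholomorphic to $\CC^k\times L\times(\Sph)^m$, for some $k,m\geq 0$ and some simply connected complex semisimple Lie group $L$. In particular, $X$ itself has this form if $p=0$.
\end{theorem}

We will use the following two results of Onishchik (see also \cite{Akh}).

\begin{itemize}
\item[(O1)] If a compact simple Lie algebra is the sum of two isomorphic proper subalgebras, then it is $\sog(8)$, the subalgebras are isomorphic to $\sog(7)$, and their intersection is $\ggo_2$. This is read off from the list of all factorizations in \cite{On1}.
\item[(O2)] If the Lie algebra of a connected complex semisimple group $\bS$ is the sum of the Lie algebras of two reductive algebraic subgroups $A_1,A_2$, then $\bS=A_1A_2$ (see \cite{On2}).
\end{itemize}

The $\pm1$-eigenspaces of an involution of a Lie algebra $\ug$ will be denoted by $\ug^\pm$.

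\begin{lemma}\label{inv}
Let $\ug$ be the Lie algebra of a compact group, $\sigma$ an automorphism with $\sigma^2=I$, and $\vg$ a subalgebra such that
$$
\ug=\vg+\sigma\vg, \qquad \vg\cap\sigma\vg\subset\ug^+.
$$
If $\ug_1$ is a $\sigma$-stable simple ideal on which $\sigma\ne I$, then $(\ug_1,\ug_1^+)\simeq(\sog(8),\sog(7))$.
\end{lemma}

\begin{proof}
Call an ideal {\it bad} if it violates the statement, and take $\ug$ of minimal dimension having a bad ideal $\ug_1$. Clearly $\vg\ne\ug$. Let $\mg$ be a maximal proper subalgebra containing $\vg$, and set
$$
\ug'=\mg\cap\sigma\mg, \qquad \vg'=\vg\cap\sigma\mg.
$$
If $x\in\ug'$ is written as $x=a+b$ with $a\in\vg$ and $b\in\sigma\vg$, then $a\in\sigma\mg$ and $b\in\mg$. Hence $\ug'=\vg'+\sigma\vg'$. So $(\ug',\vg')$ satisfies the hypotheses, and $\ug'$ has no bad ideals. In particular $\ug_1\not\subset\mg$, and thus $\ug=\mg+\ug_1$. Let $\ug_1^\perp$ be the complementary ideal and $\mg_1$ the projection of $\mg$ to $\ug_1$.

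Suppose that $\mg_1\ne\ug_1$. Then $\mg=\mg_1\oplus\ug_1^\perp$ by maximality, and $\ug_1=\mg_1+\sigma\mg_1$. By (O1), $\ug_1=\sog(8)$ and $\mg_1\cap\sigma\mg_1=\ggo_2$. The latter is a $\sigma$-stable simple ideal of $\ug'$, so $\sigma$ is the identity on it. Since $\sigma$ exchanges the two $7$-dimensional summands of
$$
\ug_1/\ggo_2=\mg_1/\ggo_2\oplus\sigma\mg_1/\ggo_2,
$$
we get $\dim\ug_1^-=7$. The only such symmetric pair is $(\sog(8),\sog(7))$, so $\ug_1$ is not bad, a contradiction.

Therefore $\mg_1=\ug_1$. Now $\mg\cap\ug_1$ is a proper ideal of $\ug_1$, hence zero, and $\mg$ is the graph of a surjective homomorphism $\ug_1^\perp\to\ug_1$. In other words, $\mg=\{x:x_1=\phi(x_2)\}$ for another simple ideal $\ug_2$ and an isomorphism $\phi:\ug_2\to\ug_1$.

If $\sigma\ug_2=\ug_2$, then the graphs of $\phi$ and $\sigma\phi\sigma$ span $\ug_1\oplus\ug_2$, and so they meet only at $0$. This is impossible, as the automorphism $\phi^{-1}\sigma\phi\sigma$ of a compact simple Lie algebra has a nonzero fixed vector (see \cite{BM}). Thus $\ug_3=\sigma\ug_2$ is a third simple ideal, and
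$$
\{x\in\ug_1\oplus\ug_2\oplus\ug_3: x_1=\phi(x_2)=\sigma\phi\sigma(x_3)\}
$$
is a $\sigma$-stable ideal of $\ug'$. It projects isomorphically and $\sigma$-equivariantly onto $\ug_1$, so it is bad. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leaves}]
We replace $F$ by its universal cover, and $K$ by the effective group which covers its action. The isotropy group, still called $H$, is compact and connected, since it is the linear isotropy group of the original action on the leaf. Both conclusions of Proposition \ref{double} remain true.

Let $Q\subset\bK$ be the isotropy group at $o$ and $\qg$ its Lie algebra. By \eqref{transv}, all the orbits of the action $a(x,y)=(ax,\sigma(a)y)$ of $\bK$ on $F\times F$ are open, so this action is transitive. Putting $\bH=Q\cap\sigma Q$, we obtain
\begin{equation}\label{three}
F=\bK/Q=\sigma Q/\bH, \qquad F\times F=\bK/\bH.
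\end{equation}
The first two identifications are holomorphic. As $F$ is simply connected, $Q$ and $\bH$ are connected. The Lie algebra of $\bH$ is $\hg_\CC$.

\smallskip\noindent{\it Step 1: maximal compact subgroups.}
Let $\sg$ be a Levi subalgebra of $\kg$, with Cartan decomposition $\sg=\ug^+\oplus i\ug^-$. Then $\ug=\ug^+\oplus\ug^-$ is a compact form of $\sg_\CC$, and $\sigma=\pm I$ on $\ug^\pm$. Let $U\subset\bS\subset\bK$ be the connected subgroups corresponding to $\ug\subset\sg_\CC$. Both are simply connected, and $U$ is maximal compact in $\bK$. After moving $o$, we can assume that $V=U\cap Q$ is maximal compact in $Q$. Set $W=V\cap\sigma V\subset\bH$.

A quotient of connected Lie groups is homotopy equivalent to the quotient of nested maximal compact subgroups, which is a closed manifold. Comparing the top degrees of mod $2$ homology in \eqref{three}, we see that the maximal compact subgroups of $\bH$ have dimension $2\dim V-\dim U$. On the other hand,
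$$
\dim W=2\dim V-\dim(\vg+\sigma\vg)\geq 2\dim V-\dim U.
$$
It follows that $W$ is maximal compact in $\bH$ and that $\vg+\sigma\vg=\ug$.

The subalgebra $\wg\subset\hg_\CC$ is $\sigma$-stable. An element of $\wg\cap i\hg$ acts on $T_oF$ as a self-adjoint map generating a relatively compact group, so it is zero. Therefore
\begin{equation}\label{fact}
\ug=\vg+\sigma\vg, \qquad \wg=\vg\cap\sigma\vg\subset\hg\cap\ug^+.
\end{equation}

Since $\pi_1(\bK)=\pi_2(\bK)=0$, there is a natural isomorphism $\pi_2(F\times F)\simeq\pi_1(\bH)=\pi_1(W)$. The involution $\sigma$ exchanges the two factors of $F\times F$, and it is the identity on $W$. This forces $\pi_2(F)=0$. Consequently $Q$, $\bH$, $V$ and $W$ are simply connected. In particular, $\wg$ is semisimple and $\vg_\CC$ is a Levi subalgebra of $\qg$.

\smallskip\noindent{\it Step 2: splitting off a vector space.}
Let $Y=\bS/U^+_\CC$, where $U^+_\CC$ is the connected subgroup with Lie algebra $\ug^+_\CC$. This is a simply connected complex symmetric space, on which $\bK$ acts through the projection $\bK\to\bS$. By \eqref{fact}, the projection $\sigma\vg\to\ug^-$ is onto and has kernel $\wg$. Hence
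$$
\ug=\sigma\vg+\ug^+, \qquad \dim_\CC Y=\dim\vg-\dim\wg.
$$
By (O2), the group $(\sigma V)_\CC$ is transitive on $Y$. The same then holds for every Levi subgroup of $\sigma Q$, as these are all conjugate. Furthermore, $\bH$ fixes a point $y\in Y$, because $H$ is compact and so the image of $\hg$ in $\sg$ is conjugate to a subalgebra of $\ug^+$.

By a theorem of Mostow \cite{Mst}, the compact group $\Ad(H)$ preserves some Levi subalgebra $\lgo$ of $\overline{\qg}$. The subalgebra $\lgo+\wg_\CC$ is semisimple, so $\wg_\CC\subset\lgo$. Let $L_1\subset\sigma Q$ be the Levi subgroup with Lie algebra $\lgo$, and consider the connected complex Lie group $A=L_1\bH$. We have
$$
\dim_\CC A/\bH=\dim\lgo-\dim(\lgo\cap\hg_\CC)\leq\dim\vg-\dim\wg=\dim_\CC Y.
$$
The equivariant surjection $A/\bH\to Y$, $a\bH\mapsto ay$, is thus a covering, and so a biholomorphism.

Write $\sigma Q=R\rtimes L_1$ with $R$ solvable and simply connected. Then $A=(A\cap R)\rtimes L_1$ and $A\cap R$ is connected. Recall that a connected complex subgroup of a simply connected complex solvable Lie group is closed, with quotient biholomorphic to a vector space. So $A$ is closed and $\sigma Q/A\simeq\CC^k$. The principal $A$-bundle $\sigma Q\to\CC^k$ is holomorphically trivial by Grauert's theorem \cite{Grt}, and we conclude that
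$$
F=\sigma Q/\bH\simeq\CC^k\times Y.
$$

\smallskip\noindent{\it Step 3: the factors of $Y$.}
The space $Y$ has one factor for each minimal $\sigma$-stable ideal of $\ug$. A pair of simple ideals exchanged by $\sigma$ gives a simply connected complex simple Lie group. A simple ideal on which $\sigma=I$ gives a point. By \eqref{fact} and Lemma \ref{inv}, any other one gives $\mathrm{Spin}(8,\CC)/\mathrm{Spin}(7,\CC)=\Sph$, concluding the proof of the theorem.
\end{proof}

The proof also restricts the groups which can act.

\begin{corollary}\label{levi}
If $X=G/H$ is unimodular and $p=0$, then every simple ideal of a Levi subalgebra of $\ggo$ is compact, complex, or isomorphic to $\sog(7,1)$. If moreover $H$ is trivial, then all of them are complex and $X\simeq\CC^k\times L$.
\end{corollary}

\begin{proof}
Here $K=G$, and the first claim is Step 3 above. If $H$ is trivial, then $\ug=\vg\oplus\sigma\vg$ by \eqref{fact}, so $\dim\ug^+=\dim\ug^-$. A complex ideal contributes equally to both sides, while the other two kinds contribute more to $\ug^+$.
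\end{proof}

\section{Immortal and ancient solutions}\label{imm-sec}

From now on, $M=\Gamma\backslash X$ is a compact locally homogeneous manifold. We fix a locally homogeneous metric $\omega_h$ and write $p=p(\omega_h)$. The group $\widehat{G}$ of holomorphic isometries of $X$ acts properly and contains $\Gamma$ as a cocompact lattice, so it is unimodular. Thus $X$ is unimodular, with $G$ the identity component of $\widehat{G}$.

Any CRF-solution on $M$, locally homogeneous or not, can be written as
\begin{equation}\label{scalar}
\omega(t)=\omega_0-2tp+\ddb\varphi, \qquad \frac{\partial\varphi}{\partial t}=2\log\frac{\omega(t)^n}{\omega_h^n}, \qquad \varphi(0)=0.
\end{equation}
By \cite[Theorem 1.2]{TW1}, its maximal time is the supremum of those $t$ for which $\omega_0-2tp+\ddb\psi>0$ for some smooth $\psi$. Recall that $K_M^{\pm1}$ is {\it pseudoeffective} if $\mp p+\ddb u\geq 0$ as a current for some $u\in L^1(M)$.

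\begin{lemma}\label{avg}
The following conditions are equivalent: some CRF-solution on $M$ is immortal; all of them are; $K_M$ is pseudoeffective; $p\leq 0$. Likewise, the following are equivalent: some CRF-solution is ancient; $K_M^{-1}$ is pseudoeffective; $p\geq 0$.
\end{lemma}

\begin{proof}
We use the usual symmetrization $\alpha\mapsto\int_{\Gamma\backslash\widehat{G}}g^*\alpha\,dg$ of $\Gamma$-invariant forms and currents on $X$, where $dg$ is the invariant probability measure. It preserves positivity, fixes $p$, commutes with $\ddb$ and takes functions to constants. Applied to $\mp p+\ddb u\geq 0$, it gives $\mp p\geq 0$. Applied to \eqref{scalar}, it gives $\omega_0'-2tp>0$ for a fixed form $\omega_0'$, and we let $t\to\pm\infty$. Conversely, if $p\leq 0$ then every solution is immortal by the formula for the maximal time, and if $p\geq 0$ then $\omega_h-2tp$ is an ancient solution. The remaining implications hold with $u=0$.
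\end{proof}

In particular, $M$ has an eternal solution if and only if $p=0$, which happens if and only if its first Bott-Chern class vanishes. That case is covered by Theorem \ref{leaves}.

When $p$ is semidefinite, $B$ is a simply connected homogeneous K\"ahler manifold by Proposition \ref{lift}. The theorem of Dorfmeister and Nakajima \cite{DN} then gives a holomorphic fiber bundle
\begin{equation}\label{DN}
B\longrightarrow D, \qquad\mbox{with fiber}\quad Z=\CC^a\times C.
\end{equation}
Here $D$ is a homogeneous bounded domain, $C$ is a flag manifold (i.e. a simply connected compact homogeneous K\"ahler manifold), and the induced metric on $Z$ is a product which is flat on $\CC^a$. By \cite{VGP}, $D$ is biholomorphic to a Siegel domain, which is convex. The group $G$ permutes the fibers of \eqref{DN}, since $Z$ has no nonconstant bounded holomorphic functions. A holomorphic Killing field of $Z$ is the sum of a field on $C$ and a field $z\mapsto Tz+b$ on $\CC^a$, with $T$ skew-hermitian.

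\begin{theorem}\label{main}
Let $X$ be the universal cover of a compact locally homogeneous manifold admitting an immortal CRF-solution, or more generally let $X$ be unimodular with $p\leq 0$. Then there is a biholomorphism
$$
X\simeq D\times\CC^k\times L\times(\Sph)^m,
$$
where $D$ is a homogeneous bounded domain and $L$ is a simply connected complex semisimple Lie group. The form $-p$ is the pullback of a homogeneous K\"ahler form $\chi$ on $D$.
\end{theorem}

\begin{remark}
Thus $X$ is Stein, and it is homotopy equivalent to a product of a compact Lie group and $7$-spheres. For instance, every CRF-solution on Kanda's solvmanifold \cite{Knd} becomes singular in finite time, although the manifold is aspherical.
\end{remark}

\begin{proof}
We have $p\leq 0$ by Lemma \ref{avg}. We claim that the fiber $Z$ of \eqref{DN} through $\pi(o)$ is a point. Let $\xi\in\ggo$ be such that $\xi_B$ is tangent to $Z$ at $\pi(o)$. Then $\xi_B$ restricts to a holomorphic Killing field of $Z$, and so $J\xi_B$ is complete on $Z$. By Proposition \ref{lift}, (ii), the integral curve of $J\xi_X$ through $o$ is defined on $\RR$.

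According to \eqref{second}, the exponential polynomial $\rho$ is positive and log-concave on $\RR$. After multiplying it by $e^{cs}$ for a suitable $c\in\RR$, we have $\rho'(0)=0$, and hence $0<\rho\leq\rho(0)$. An exponential polynomial which is bounded on $\RR$ has the form $\sum c_je^{i\lambda_js}$ with $\lambda_j\in\RR$. So $\rho(s)$ tends to $\rho(0)$ along sequences going to $+\infty$ and to $-\infty$, and the concave function $\log\rho$ must be constant. Thus $p(\xi_X,J\xi_X)=0$ at $o$, that is, $\xi_B$ vanishes at $\pi(o)$. This proves the claim.

Therefore $B=D$, and we take $\chi=-p_B$. By Proposition \ref{lift}, (iii), $X\simeq D\times F$. In particular $F$ is simply connected, and Theorem \ref{leaves} completes the proof.
\end{proof}

\begin{theorem}\label{ancient}
Let $X$ be the universal cover of a compact locally homogeneous manifold admitting an ancient CRF-solution, or more generally let $X$ be unimodular with $p\geq 0$. Then $\pi:X\to B$ is a holomorphic fiber bundle over a flag manifold, $p$ is the pullback of a K\"ahler form on $B$, and the fiber is covered by $\CC^k\times L\times(\Sph)^m$.
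\end{theorem}

\begin{proof}
In view of Lemma \ref{avg}, Proposition \ref{lift} and Theorem \ref{leaves}, we only need to show that $B=C$ in \eqref{DN}. Let $\xi\in\ggo$, and let $x(s)$ be the maximal integral curve of $J\xi_X$ through $o$. By \eqref{second}, $\log\rho$ is convex on its domain, so $\rho$ cannot vanish at a finite endpoint. By Lemma \ref{escape}, $x(s)$ is defined on $\RR$. The entire curve $r+is\mapsto\exp(r\xi)x(s)$ has constant image in $D$. As $\xi$ is arbitrary, $D$ is a point and $B=\CC^a\times C$.

The convex function $\log\rho$ is bounded above by $c(1+|s|)$ for some $c$, so its derivative is bounded. By \eqref{second}, $|\xi_B|^2$ is integrable along $\pi(x(s))$. The $\CC^a$-component of $\xi_B$ along this curve is $e^{isT}w$, where $iT$ is self-adjoint and $w$ is the component at $\pi(o)$. This is square integrable on $\RR$ only if $w=0$. Since $G$ is transitive on $B$, we obtain that $a=0$.
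\end{proof}

A shrinking Chern-Ricci soliton on a solvable Lie group was found in \cite{LR}. The following corollary shows that no such soliton, in any dimension, can cover a compact quotient $\Gamma\backslash G$.

\begin{corollary}
A unimodular Lie group admits no shrinking Chern-Ricci soliton, in the sense of \cite{LR}, with $p\ne 0$.
\end{corollary}

\begin{proof}
We may assume that $G$ is simply connected. By \cite[Proposition 4.2]{LR}, such a soliton has $p\geq 0$ and $\kg=\Ker p$ is an ideal. Then $B=G/K$ is both a Lie group and a flag manifold. Flag manifolds have positive Euler characteristic, so $B$ is a point and $p=0$.
\end{proof}

\section{Convergence}\label{conv-sec}

Assume that the flow on $M=\Gamma\backslash X$ is immortal. The group $\Gamma$ preserves $p$, so it maps into the group $I$ of holomorphic isometries of $(D,\chi)$. Let $\Lambda\subset I$ be the closure of its image. Then $\Lambda\backslash D$ is a compact metric space with the quotient distance, and $I/\Lambda$ is compact.

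\begin{proposition}\label{conv}
Let $\omega(t)$ be the CRF-solution on $M$ starting at $\omega_0$.
\begin{itemize}
\item[(i)] If $\omega_0=\omega_h$, then $(M,\omega(t)/2t)$ converges to $\Lambda\backslash D$ in the Gromov-Hausdorff sense, as $t\to\infty$.
\item[(ii)] For an arbitrary $\omega_0$, every sequence $t_j\to\infty$ has a subsequence along which $\omega(t)/2t$ converges as currents. The limit lifts to $\pi^*(\chi+\ddb\psi)$, for a bounded $\Lambda$-invariant function $\psi$ on $D$.
\end{itemize}
\end{proposition}

\begin{remark}
Part (i) accounts for the circles, curves and tori obtained as limits for Inoue surfaces, properly elliptic surfaces and Oeljeklaus-Toma manifolds (see \cite{TW2,FV}). In part (ii), we do not claim that the limit is unique.
\end{remark}

\begin{proof}
In (i), we have $\omega(t)/2t=\pi^*\chi+\omega_h/2t$. The distance functions decrease with $t$ and are equicontinuous for $t\geq 1$, so they converge uniformly. They are bounded below by the pullback of the distance of $\Lambda\backslash D$. Conversely, for $x,x'\in X$ and $\gamma\in\Gamma$, any path from $\pi(x)$ to $\pi(\gamma x')$ lifts to a path from $x$ to $\gamma x'$, whose length tends to the $\chi$-length of the first. Part (i) follows.

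For (ii), choose $c\geq 1$ with $c^{-1}\omega_h\leq\omega_0\leq c\,\omega_h$. The ratio of $(\omega_0-2tp)^n$ to $(\omega_h-2tp)^n$ lies in $[c^{-n},c^n]$, and $(\omega_h-2tp)^n/\omega_h^n$ depends only on $t$. The maximum principle applied to \eqref{scalar} gives
$$
\max\varphi-\min\varphi\leq 4nt\log c.
$$
The functions $(\varphi-\max\varphi)/2t$, $t\geq 1$, are thus uniformly bounded and uniformly quasi-plurisubharmonic. They subconverge in $L^1$ to a bounded quasi-plurisubharmonic $\psi$ with $-p+\ddb\psi\geq 0$. The lift of $\psi$ is plurisubharmonic on each fiber of $\pi$, hence constant there. The resulting function on $D$ is $\Gamma$-invariant, and so $\Lambda$-invariant by continuity of the action on $L^1_{\rm loc}$.
\end{proof}

\section{Kodaira dimension}\label{kod-sec}

Inoue surfaces have nef canonical bundle and no pluricanonical sections, so abundance fails for locally homogeneous manifolds. We now show that the absence of sections is the only way in which it can fail.

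\begin{theorem}\label{abund}
Let $M$ be a compact locally homogeneous manifold with $H^0(M,K_M^j)\ne 0$ for some $j\geq 1$. Then $\Lambda$ is discrete, $D$ is symmetric, and a power of $K_M$ is the pullback of an ample line bundle under $M\to\Lambda\backslash D$. In particular, $K_M$ is semiample and the Kodaira dimension of $M$ equals $\dim D$.
\end{theorem}

Two known facts will be used. By a theorem of Dorfmeister \cite{Drf}, the group $I$ contains a connected split solvable subgroup $S$ which is simply transitive on $D$. Such a subgroup has real eigenvalues on the whole of $\Lie\Aut(D)$. Indeed, this Lie algebra is centerless and algebraic, and the elliptic Jordan component of an element of $\Lie S$ commutes with $S$ and vanishes somewhere on $D$, so it is zero. Secondly, a connected linear group which is triangular over $\RR$ has a fixed point in every nonempty compact invariant subset of a real Grassmannian (see \cite{Vnb}).

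\begin{proof}
The bundle $K_M$ is pseudoeffective, so Theorem \ref{main} applies. The curvature of $K_X$ is pulled back from $D$, and the fibers of $\pi$ are simply connected. By taking sections which are parallel along the fibers, we obtain that $K_X=\pi^*\mathcal{L}$, where $\mathcal{L}$ is a $\Gamma$-equivariant hermitian holomorphic line bundle on $D$ with curvature form $\chi$. Any pluricanonical section of $M$ is bounded, hence constant along the fibers, and so it descends to $D$.

Let $\tau\ne 0$ be such a section of $\mathcal{L}^j$, and put $u=\frac{1}{j}\log|\tau|^2$. The function $u$ is $\Lambda$-invariant and attains its maximum at some $y_0\in D$. On the connected open set $\{\tau\ne 0\}$ we have $\ddb u=-\chi$. As in \eqref{moment}, for each $\xi\in\Lie\Lambda$ the function $u_\xi=du(J\xi_D)$ satisfies
$$
du_\xi=-2\chi(\xi_D,\cdot).
$$
The right-hand side is a closed form on the simply connected manifold $D$, so $u_\xi$ extends smoothly to $D$. Note that $u_\xi(y_0)=0$.

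Let $\mathcal{H}$ be the finite-dimensional space of functions on $D$ whose differential is $-2\chi(\xi_D,\cdot)$ for some $\xi\in\Lie I$. As an $I$-module, it is an extension of $\Lie I$ by the constants. Hence $S$ is triangular over $\RR$ on $\mathcal{H}$. The subspace
$$
\mathcal{E}=\{u_\xi:\xi\in\Lie\Lambda\}\subset\mathcal{H}
$$
is $\Lambda$-invariant, so its $I$-orbit in the Grassmannian is compact. This orbit contains a fixed point of $S$, that is, some conjugate of $S$ preserves $\mathcal{E}$. The common zero set of $\mathcal{E}$ contains $y_0$ and is invariant under a transitive group. Therefore $\mathcal{E}=0$, and so $\Lie\Lambda=0$.

Thus $\Lambda$ is the image of $\Gamma$, and it is a cocompact lattice in $\Aut(D)$. This group is then unimodular, so $D$ is symmetric by a theorem of Hano \cite{Hn}. The kernel of $\Gamma\to\Lambda$ acts on $\mathcal{L}^j$ by constants of modulus one and fixes $\tau$, so it acts trivially. Hence $\mathcal{L}^j$ defines a positive line bundle on the compact orbifold $\Lambda\backslash D$, and a power of it is very ample by \cite{Bly}. This completes the proof.
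\end{proof}

\section{Examples}\label{ex-sec}

\begin{example}
The group $\mathrm{Spin}(7,1)$, embedded in $\mathrm{SO}(8,\CC)$ by a half-spin representation, acts properly and transitively on $\Sph$, with isotropy the compact group $G_2$ (see \cite{KY}). It preserves a holomorphic volume form. By \cite{Brl} it has torsion-free cocompact lattices, and the quotients are locally homogeneous with trivial canonical bundle. The groups $L$ and the bounded symmetric domains also have compact quotients by \cite{Brl}. Taking products with a torus, we see that every $D\times\CC^k\times L\times(\Sph)^m$ with $D$ symmetric occurs in Theorem \ref{abund}. When $D$ is a point, the flow has an eternal solution.
\end{example}

\begin{example}
Non-symmetric domains occur in Theorem \ref{main}, by a variant of the construction of Oeljeklaus and Toma \cite{OT}. Consider the tube over the Vinberg cone,
$$
D=\{z=x+iy\in\CC^5: a_1,a_2,a_3>0\},
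$$
where $a_1=y_1$, $a_2=y_2-y_4^2/y_1$ and $a_3=y_3-y_5^2/y_1$. This domain is not symmetric. Let $N$ be the $7$-dimensional nilpotent group generated by the real translations, the maps
$$
(z_2,z_4)\mapsto(z_2+2bz_4+b^2z_1,\,z_4+bz_1), \qquad b\in\RR,
$$
and their analogues in $(z_3,z_5)$. Together with the dilations
$$
z\mapsto(t_1^2z_1,\,t_2^2z_2,\,t_3^2z_3,\,t_1t_2z_4,\,t_1t_3z_5), \qquad t_j>0,
$$
it generates a group which is simply transitive on $D$. The obvious basis of $\ngo$ has integer structure constants, and the dilations multiply its vectors by Laurent monomials in $t$.

Take a cubic number field with one real embedding, and a unit $\varepsilon>1$ with nonreal conjugate $e^\theta$, so that $|e^\theta|^2=\varepsilon^{-1}$. Let $s\in\RR^3$ act on $D$ and $N$ through $t_j=\varepsilon^{s_j}$, and on the complexification $N_\CC$ through $t_j=e^{\theta s_j}$. Then $G=\RR^3\ltimes(N\times N_\CC)$ acts holomorphically and simply transitively on $D\times N_\CC\simeq D\times\CC^7$. The span of our basis over the ring of integers is a $\ZZ^3$-invariant lattice in $\ngo\oplus\ngo_\CC$, closed under the bracket. Its exponential generates a lattice $\Gamma_0$ of $N\times N_\CC$, and $\Gamma=\ZZ^3\ltimes\Gamma_0$ is cocompact in $G$.

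The real Jacobian of $s$ on $D\times\CC^7$ is $t_1^6t_2^2t_3^2$, with $t_j=\varepsilon^{s_j}$. The invariant volume form thus has density $(a_1^3a_2a_3)^{-1}$, and
$$
p=\ddb\log(a_1^3a_2a_3)\leq 0,
$$
since each $a_j$ is a concave function of $y$. The flow on $\Gamma\backslash G$ is therefore immortal. By Theorem \ref{abund}, this manifold has Kodaira dimension $-\infty$.
\end{example}

\begin{example}
The biholomorphism type of $X$ does not decide immortality. Let $G'=\CC^*\ltimes\CC^2$ be the group of transformations of $X=\mathrm{SL}_2(\CC)\times\CC$ given by
$$
(g,w)\mapsto(gb^{-1},\lambda^{-2}w+c), \qquad b=\left[\begin{smallmatrix}\lambda&\ast\\ 0&\lambda^{-1}\end{smallmatrix}\right], \quad c\in\CC.
$$
With $\mathrm{SU}(2)$ acting by left multiplication, $\mathrm{SU}(2)\times G'$ is transitive and has compact isotropy. The weights of $\CC^*$ on $\CC^2$ are $\lambda^{\pm2}$. So $G'$ has a bi-invariant holomorphic volume form, and a real quadratic unit of norm one provides a cocompact lattice $\Gamma\subset G'$. Since $X\to\CC P^1$ is a principal $G'$-bundle, $M=\Gamma\backslash X$ is compact, and $p$ is the pullback of the Ricci form of the round sphere. Hence every CRF-solution on $M$ becomes singular in finite time, although $X$ appears in the list of Theorem \ref{main}.
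\end{example}

\begin{example}
Unimodularity cannot be dropped. On $(\CC^2\smallsetminus\{0\})\times\CC$, the metric
$$
|z|^{-2}|dz|^2+|z|^4|dw|^2
$$
has constant determinant, so it is Chern-Ricci flat. It is invariant under the simply transitive group of maps $(z,w)\mapsto(\lambda Az,\lambda^{-2}w+c)$, where $\lambda>0$, $A\in\mathrm{SU}(2)$ and $c\in\CC$. However, this manifold is not Stein.
\end{example}

\end{document}
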